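\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\per}{\mathrm{per}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\av}{\operatorname{Av}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf The Density of States at the Node\\ of a Weakly Disordered Weyl Semimetal}

\bigskip
{\bf Abstract}
\end{center}

\noindent We show that the density of states of the three-dimensional Weyl operator with a Gaussian random potential is bounded away from zero near the nodal energy, at every disorder $\lambda>0$. As $\lambda\to0$, its size there is $\exp(-(S_*+o(1))/\lambda^2)$, where $S_*$ is the least Gaussian action of a potential that binds a zero mode. This proves the rare-region prediction of Nandkishore, Huse and Sondhi, and rules out a phase with vanishing nodal density of states.

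\section{Introduction and Results.}

We use the approach to weak disorder of Hislop, Klopp and Schenker \cite{HKS}, which builds on \cite{CHK}, to find the exact exponential order of the density of states (DOS) at energy zero for the random Weyl operator
\begin{equation}
H_\lambda=D+\lambda V,\qquad D=-i\sigma\cdot\nabla,
\end{equation}
on $L^2(\R^3;\mathbb C^2)$. Here $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices and $\lambda>0$. The DOS of $D$ is $E^2/(2\pi^2)$, which vanishes at the node $E=0$. Whether this zero survives weak disorder has been disputed in the physics literature. We prove that it does not.

The potential is the stationary Gaussian field $V=u*W$, where $W$ is real white noise on $\R^3$. We write $\jb{x}=(1+|x|^2)^{1/2}$ and make two assumptions on $u$.

\head{Hypothesis (H1).} {\it The function $u$ is nonnegative, even, and not almost everywhere zero.}

\head{Hypothesis (H2).} {\it We have $\jb{x}^mu\in L^2$ for all $m$. For some $\beta>0$ and all $|y|\le1$, we have $\|\jb{x}^2(u(\cdot+y)-u)\|_2\le C|y|^\beta$.}

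\medskip\noindent
The covariance of $V$ is $u*u$. The covariances $e^{-|x|^2}$ and $e^{-|x|}$ are both allowed, the second with $u$ a multiple of $e^{-|x|}/|x|$. Almost surely $V$ is continuous, hence the sum of a smooth and a bounded function, so $H_\lambda$ is essentially self-adjoint on $C_0^\infty$ \cite[Theorem 4.3]{Th}. Let $Q_y$ be the unit cube centered at $y\in\Z^3$, and $\chi_y$ its characteristic function. The DOS measure is
\begin{equation}
\nu_\lambda(I)=\E\{\Tr\chi_0 1_I(H_\lambda)\chi_0\}.
\end{equation}
Our first result holds at every disorder.

\head{Theorem 1.1.} {\it Assume (H1) and (H2). The measure $\nu_\lambda$ has a density $\rho_\lambda$. There are constants $0<c,C<\infty$, depending only on $u$, such that for every $\lambda>0$ and almost every $E\in\R$,
\begin{equation}\label{thm1}
\frac c\lambda\, e^{-C(1+E^2)/\lambda^2}\le\rho_\lambda(E)\le\frac C\lambda(1+\lambda+|E|)^4 .
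\end{equation}}

The behavior at the node as $\lambda\to0$ is governed by the number
\begin{equation}
S_*=\inf\big\{\tfrac12\|w\|_2^2:\ w\in L^2(\R^3;\R),\ \ \ker_{L^2}(D+u*w)\ne\{0\}\big\}.
\end{equation}
Our main result is the following.

\head{Theorem 1.2.} {\it Assume (H1) and (H2). Then $0<S_*<\infty$. For every $\tau>0$ there is $\lambda_0>0$ such that, for $0<\lambda<\lambda_0$,
\begin{equation}\label{thm2}
e^{-(S_*+\tau)/\lambda^2}\le\rho_\lambda(E)\le e^{-(S_*-\tau)/\lambda^2}
\end{equation}
for almost every $E$ with $|E|\le e^{-3S_*/(4\lambda^2)}$.}

\medskip
Disorder is perturbatively irrelevant at a Weyl node. This led to the prediction, going back to Fradkin \cite{Fr}, that the nodal DOS vanishes up to a critical disorder. Nandkishore, Huse and Sondhi \cite{NHS} argued instead that rare wells which bind a zero mode produce a DOS of order $e^{-\mathrm{const}/\lambda^2}$, the constant being the action of an optimal fluctuation. Buchhold, Diehl and Altland \cite{BDA} analyzed the fluctuations around such wells in the continuum model, and concluded that the nodal DOS does vanish. Simulations on the lattice \cite{PHD} and for a single cone \cite{WHDP} favor \cite{NHS}. We refer to \cite{PW} for a review of the debate.

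We know of no earlier proof of either inequality in \eqref{thm2}, or of the positivity in \eqref{thm1}. The closest rigorous work on semimetals is that of Antinucci, Fresta and Porta \cite{AFP}, who treat a hierarchical model. For lattice Anderson models, positivity of the DOS goes back to Wegner \cite{We}; see Hislop and M\"uller \cite{HM}. That argument uses the finite rank of a change of boundary conditions, which is lost in the continuum. For continuum Schr\"odinger operators, a lower bound was obtained in \cite{DGHKM} within the region of localization.

The two theorems immediately give a statement that does not refer to a version of the density.

\head{Corollary 1.3.} {\it Let $\rho^-(\lambda)$ and $\rho^+(\lambda)$ be the lower and upper limits of $\nu_\lambda([-E,E])/(2E)$ as $E\downarrow0$. Then $0<\rho^-(\lambda)\le\rho^+(\lambda)<\infty$ for every $\lambda>0$, and
$\lim_{\lambda\to0}\lambda^2\log\rho^\pm(\lambda)=-S_*$.}

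\medskip
Let us explain what we take from \cite{CHK,HKS}. Averaging over the disorder costs a factor $1/\lambda$. In those papers, the resolvent of a reference operator is first inserted on both sides of the spectral projector. The perturbation then appears twice, and its smallness pays for the averaging. With $D$ as the reference operator, this gains only a power of $\lambda$. We put almost all of the disorder into the reference operator, and leave out only the places where the local action exceeds a number $S<S_*$. The remaining perturbation is exponentially rare, and this gives the upper bound in \eqref{thm2}.

The main work is to show that the Green function of this reference operator decays almost like that of $D$, over exponentially long distances. For this we borrow correctors from homogenization \cite{AL}, and control them by concentration of measure, in the spirit of \cite{GO,BDH}. A Ward identity and a reflection symmetry determine the mean of the corrector.

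Theorem 1.1 is proved in section 2. The reference operator is studied in section 3, and Theorem 1.2 is proved in section 4. Section 5 contains an application to Schr\"odinger operators and some open questions.

\section{Proof of Theorem 1.1.}

We fix a smooth function $0\le\theta\le1$, equal to one on the ball $B(0,1)$ and supported in $B(0,2)$. For a scalar function $g$, the symbol $(Dg)$ means multiplication by $-i\sigma\cdot\nabla g$. The norms $\|u\|_{L^2(Q_y)}$ decay faster than any power of $|y|$. Young's inequality on $\Z^3$ therefore gives
\begin{equation}\label{conv}
\sum_y\sup_{Q_y}|u*w|^2\le C\|w\|_2^2 .
\end{equation}
In particular, $\|u*w\|_q\le C\|w\|_2$ for $2\le q\le\infty$.

Part (i) of the next lemma is the usual spectral averaging bound \cite{CH}. Part (ii) reverses it in the presence of one approximate eigenfunction.

\head{Lemma 2.1.} {\it Let $H$ be self-adjoint, $a\ge0$ bounded, $I$ a compact interval, and $P_s=1_I(H+sa)$.

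(i) For every vector $\varphi$, we have $\int_\R\|P_sa^{1/2}\varphi\|^2ds\le|I|\,\|\varphi\|^2$.

(ii) Let $f$ be in the domain of $H$, and let $\kappa>0$. Suppose that for all $z$ in a complex neighborhood of $I$ we have $(H-z)f=a^{1/2}r_z$ with $\|r_z\|\le\frac\kappa4\|a^{1/2}f\|$. Then
\begin{equation}
\int_{-\kappa}^\kappa\|P_s\,af\|^2ds\ge\tfrac12|I|\,\|a^{1/2}f\|^2 .
\end{equation}}

\noindent{\bf Proof.} For $\Im z>0$ and $\Im\xi\ge0$, put $T(\xi)=a^{1/2}(H-\xi a-z)^{-1}a^{1/2}$. This is analytic in $\xi$ up to the real axis. It satisfies $\Im T\ge(\Im\xi)T^*T$, so $\|T(\xi)\|\le1/\Im\xi$. By the Herglotz representation,
\[
\langle\varphi,T(\xi)\varphi\rangle=\int\frac{d\mu_z(s)}{s-\xi},\qquad
d\mu_z(s)=\frac1\pi\Im\langle\varphi,T(s)\varphi\rangle\,ds,
\]
with $\mu_z(\R)\le\|\varphi\|^2$. We integrate this inequality over $\operatorname{Re}z$ in an open interval containing $I$, and let $\Im z\downarrow0$. Stone's formula and Fatou's lemma give (i).

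For (ii), take $\varphi=a^{1/2}f$. Then $\varphi=T(i\kappa)(r_z-i\kappa\varphi)$. Pairing with $\varphi$ and taking real parts, we get
\[
\tfrac34\|\varphi\|^2\le\kappa\Im\langle\varphi,T(i\kappa)\varphi\rangle
=\int\frac{\kappa^2\,d\mu_z(s)}{s^2+\kappa^2}
\le\tfrac12\mu_z([-\kappa,\kappa])+\tfrac12\|\varphi\|^2 .
\]
Thus $\mu_z([-\kappa,\kappa])\ge\frac12\|\varphi\|^2$. We integrate over $\operatorname{Re}z\in I$, and use Stone's formula and dominated convergence on $[-\kappa,\kappa]$. $\Box$

\medskip
As in \cite{We}, we vary the potential in one positive direction. If $h\ge0$ and $\|h\|_2=1$, then $W=W^\perp+th$, where $t=\langle h,W\rangle$ is standard normal and independent of $W^\perp$. Accordingly, $V=V^\perp+ta$ with $a=u*h\ge0$. We write $P=1_I(H_\lambda)$ and $E_I=\max_{E\in I}|E|$.

\head{Lemma 2.2.} {\it Let $h$ be as above, with $a=u*h>0$ everywhere. Let $w\in L^2$ be real, let $0\ne f\in H^1$ have compact support, and put
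\[
\kappa_0=4\,\|a^{-1/2}(D+u*w)f\|_2\big/\|a^{1/2}f\|_2 .
\]
There are $c,C>0$, depending on $u,f,h$, such that for all $\lambda$ and $I$,
\begin{equation}\label{low}
\nu_\lambda(I)\ge\frac c\lambda|I|\exp\Big(-\frac{(\|w\|_2+\kappa_0+C(\lambda+E_I))^2}{2\lambda^2}\Big).
\end{equation}}

\noindent{\bf Proof.} Since $af$ is supported in finitely many unit cubes, stationarity gives $\nu_\lambda(I)\ge c\,\E\|Paf\|^2$. Put $H=D+u*w+\lambda V^\perp$. By the Cameron--Martin formula,
\[
\E\|Paf\|^2=\E\Big\{e^{-\langle w,W\rangle/\lambda-\|w\|_2^2/(2\lambda^2)}\,\|1_I(H+\lambda ta)af\|^2\Big\}.
\]
Choose $K$ so that $\sup_{\supp f}|V^\perp|\le K$ with probability at least $1/2$. By symmetry, with probability at least $1/4$ we have in addition $\langle w,W^\perp\rangle\le0$. On this event Lemma 2.1(ii) applies to $H$, with $\kappa=\kappa_0+C(\lambda+E_I)$. For $|\lambda t|\le\kappa$, the exponential weight times the density of $s=\lambda t$ is at least
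\[
(2\pi)^{-1/2}\lambda^{-1}\exp\big(-(\|w\|_2+\kappa)^2/(2\lambda^2)\big).
\]
Integration over $s$ gives \eqref{low}. $\Box$

\medskip
For the upper bounds, we need spectral averaging with test operators that depend on the averaging variable.

\head{Lemma 2.3.} {\it Let $H,a,I$ be as in Lemma 2.1, let $\mu>0$, and let $t$ be standard normal. If $A(t)$ is a locally Lipschitz family of Hilbert--Schmidt operators, then
\[
\E\|A(t)a^{1/2}1_I(H+\mu ta)\|_\HS^2\le\frac{C|I|}\mu\,\E\big\{(1+t^2)\|A(t)\|_\HS^2+\|A'(t)\|_\HS^2\big\},
\]
with an absolute constant $C$.}

\medskip\noindent{\bf Proof.} Put $\hat A(t)=e^{-t^2/4}A(t)$ and $\Pi_t=a^{1/2}1_I(H+\mu ta)$. On a unit interval $J$ we have $\hat A(t)=\int_J(\hat A(s)+k(t,s)\hat A'(s))\,ds$, with a scalar kernel $|k|\le1$. Hence, for $t\in J$,
\[
\|\hat A(t)\Pi_t\|_\HS^2\le2\int_J\big(\|\hat A(s)\Pi_t\|_\HS^2+\|\hat A'(s)\Pi_t\|_\HS^2\big)ds .
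\]
By Lemma 2.1(i), $\int\|B\Pi_t\|_\HS^2dt\le\mu^{-1}|I|\,\|B\|_\HS^2$ for each fixed $B$. We integrate over $t\in J$ and sum over the intervals $J$ of a partition of $\R$. $\Box$

\head{Proof of Theorem 1.1.} Let $R_0=(D-i)^{-1}$, $\theta_1=\theta$ and $\theta_2=\theta(\cdot/2)$. On the domain of $H_\lambda$,
\[
\theta_j=R_0(\theta_jH_\lambda+M_j),\qquad M_j=(D\theta_j)-(i+\lambda V)\theta_j .
\]
Using this for $j=1$ and then for $j=2$, we obtain
\begin{equation}\label{loc}
\chi_0P=\sum_{k=0}^2B_kH_\lambda^kP,
\end{equation}
where
\begin{gather*}
B_0=\chi_0R_0M_1R_0M_2,\qquad B_2=\chi_0R_0\theta_1R_0\theta_2,\\
B_1=\chi_0R_0(\theta_1R_0M_2+M_1R_0\theta_2).
\end{gather*}
The Schatten $4$-norm of $gR_0$ is at most $C\|g\|_4$ \cite[Theorem 4.1]{Si}. Let $\partial$ denote the derivative in any unit direction of the noise, and put $N=1+\lambda+\lambda\sup_{B(0,4)}|V|$. Then
\begin{equation}\label{Bk}
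B_k=B_k1_{B(0,4)},\qquad\|B_k\|_\HS+\|\partial B_k\|_\HS\le CN^{2-k}.
\end{equation}

Let $h_0$ be the function $e^{-|x|^2}$, normalized in $L^2$. Then $a=u*h_0$ is positive and continuous. Lemma 2.3 with $A=B_ka^{-1/2}$, applied conditionally on $W^\perp$, gives
\[
\nu_\lambda(I)\le3\sum_kE_I^{2k}\,\E\|B_kP\|_\HS^2\le C\lambda^{-1}(1+\lambda+E_I)^4|I| .
\]
This proves absolute continuity and the upper bound in \eqref{thm1}. The lower bound follows from Lemma 2.2 with $w=0$, $h=h_0$ and any fixed $f$, by shrinking $I$ to a Lebesgue point. $\Box$

\section{The Reference Operator.}

Let $\dot H^1=\{\psi\in L^6:\nabla\psi\in L^2\}$, with norm $\|\nabla\psi\|_2$. The map $D:\dot H^1\to L^2$ is an isometric isomorphism. Its inverse is convolution with a kernel bounded by $C|x|^{-2}$. By H\"older's inequality,
\begin{equation}\label{morrey}
\|D^{-1}g\|_\infty\le Cr^{1/2}\|g\|_6
\end{equation}
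if $g$ is supported in a ball of radius $r$. Applying this after a cutoff, we get
\begin{equation}\label{point}
|\psi(x)|\le C\big(\|\psi\|_{L^6(B(x,1))}+\|D\psi\|_{L^6(B(x,1))}\big).
\end{equation}

\head{Lemma 3.1.} {\it We have $0<S_*<\infty$. For each $S<S_*$, the operators $D+u*w:\dot H^1\to L^2$ with $w$ real and $\frac12\|w\|_2^2\le S$ are invertible, with uniformly bounded inverses.}

\medskip\noindent{\bf Proof.} Write $v=u*w$. Any solution $\psi\in\dot H^1$ of $(D+v)\psi=0$ lies in $L^2$. Indeed, $\psi=-D^{-1}v\psi$ and $v\psi\in L^{3/2}$, so $\psi\in L^3$ by the Hardy--Littlewood--Sobolev inequality. Then $v\psi\in L^{6/5}$, and so $\psi\in L^2$.

The bound $\|v\psi\|_2\le C\|w\|_2\|\nabla\psi\|_2$ shows that $S_*>0$. For $v=u*h_0$, the operator $v^{1/2}D^{-1}v^{1/2}$ is compact, self-adjoint and nonzero. If $\varphi$ is an eigenvector with eigenvalue $\mu\ne0$, then $D^{-1}v^{1/2}\varphi$ is a zero mode of $D-v/\mu$. Thus $S_*<\infty$.

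Suppose now that $\frac12\|w_n\|_2^2\le S$, $\|\nabla\psi_n\|_2=1$ and $(D+v_n)\psi_n\to0$ in $L^2$. Then $\|v_n\psi_n\|_2\to1$, so \eqref{conv} gives $\sup_y\|\chi_y\psi_n\|_2\ge c>0$ for large $n$. After translating and passing to a subsequence, $\psi_n$ converges weakly in $\dot H^1$, and strongly in $L^2_{\rm loc}$, to some $\psi\ne0$. We may also assume that $w_n\to w$ weakly, so that $v_n\to v$ pointwise and boundedly. Then $(D+v)\psi=0$ and $\frac12\|w\|_2^2\le S$, a contradiction. Hence $\|\nabla\psi\|_2\le C\|(D+v)\psi\|_2$ uniformly. Surjectivity follows by the method of continuity along $D+sv$, $0\le s\le1$. $\Box$

\medskip
We fix $0<S<S_*$. In the rest of this section, $C$ depends only on $u$ and $S$. Let $R$ be large, let $L\ge R^2$ be an odd integer, and put
\[
\T=\R^3/(L\Z)^3,\qquad\eta=1/L .
\]
We identify functions on $\T$ with periodic functions on $\R^3$, and write $|x-y|$ for the distance on $\T$. The bound \eqref{conv} holds on $\T$ as well.

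We call a real potential $U$ on $\T$ {\it subcritical} if for every $x$ there is a real $w_x\in L^2(\R^3)$ such that
\begin{equation}\label{sub}
\tfrac12\|w_x\|_2^2\le S,\qquad|U-u*w_x|\le R^{-2}\ \text{ on }B(x,2R).
\end{equation}
Such a potential satisfies $\|U\|_\infty\le C$. For any bounded real $U$ we define
\[
G=(D+U-i\eta)^{-1},\qquad\Phi=-i\eta\,G1,\qquad
F(U)=R^{-1/2}\sup_x\|\Phi-1\|_{L^6(B(x,2R))}.
\]
Here $1$ is the constant $2\times2$ identity matrix, and matrices carry the Hilbert--Schmidt norm. The corrector $\Phi$ solves
\begin{equation}\label{corr}
(D+U)\Phi=i\eta(\Phi-1).
\end{equation}

\head{Proposition 3.2.} {\it There are $0<\delta\le1/4$ and $R_1$, depending only on $u$ and $S$, with the following property. If $R\ge R_1$, $U$ is subcritical, and $F(U)\le\delta$, then
\begin{gather}
\|\Phi\|_\infty\le C,\qquad\|Gg\|_6\le C\|g\|_2,\label{sob}\\
\|\chi_xG\chi_y\|\le C_R\jb{x-y}^{-\gamma},\qquad\gamma=23/12.\label{decay}
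\end{gather}
The constant $C_R$ depends only on $u$, $S$ and $R$.}

\medskip\noindent{\bf Proof.} We partition $\T$ into equal cubes $K_j$ with centers $x_j$ and side between $R/2$ and $R$. Put $\theta_j=\theta((\cdot-x_j)/R)$ and $v_j=u*w_{x_j}$.

{\it Step 1: the bound on $\Phi$.} By \eqref{corr}, the function $g=(D+v_j)(\theta_j\Phi)$ equals
\[
(D\theta_j)\Phi+\theta_j(v_j-U)\Phi+i\eta\theta_j(\Phi-1).
\]
It is supported in $B(x_j,2R)$, and $\|g\|_6\le CR^{-1/2}$. Regarding it as a function on $\R^3$, we get $\|D^{-1}g\|_\infty\le C$ from \eqref{morrey}. Now
\[
(D+v_j)(\theta_j\Phi-D^{-1}g)=-v_jD^{-1}g,
\]
and the right side has $L^2$-norm at most $C$. Lemma 3.1 gives $\|\theta_j\Phi-D^{-1}g\|_6\le C$. Hence $\|\Phi\|_{L^6(B(x,1))}\le C$ for $x\in K_j$, and \eqref{point} gives $\|\Phi\|_\infty\le C$.

{\it Step 2: weighted bounds for the free resolvent.} Let $z=\pm i\eta$ and $\alpha=35/24$. For fixed $y$, put $n(x)=R+|x-y|$. The kernel of $(D-z)^{-1}$ on $\T$ is the periodization of $(D+z)e^{-\eta|x|}/(4\pi|x|)$. Since $\eta L=1$, it is bounded by $C|x-x'|^{-2}$. The operator
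\[
\mathcal K=(\nabla,\eta)(D-z)^{-1}
\]
is an isometry in $L^2$. Its kernel is bounded off the diagonal by $C|x-x'|^{-3}$. We claim that
\begin{equation}\label{wt}
\|n^\alpha\mathcal Kg\|_2+\|n^{\alpha-1}(D-z)^{-1}g\|_2\le C\|n^\alpha g\|_2 .
\end{equation}
We argue as in \cite{St}. Let $n_+$ and $n_-$ be the larger and the smaller of $n(x)$ and $n(x')$. Both $n^\alpha\mathcal Kn^{-\alpha}-\mathcal K$ and $n^{\alpha-1}(D-z)^{-1}n^{-\alpha}$ have kernels bounded by the symmetric kernel
\[
C|x-x'|^{-2}n_+^{\alpha-1}n_-^{-\alpha}.
\]
Its integral against $n(x')^{-3/2}$ is at most $Cn(x)^{-3/2}$. To see this, separate the regions $n(x')\le n(x)/2$ and $n(x')\ge2n(x)$, where $|x-x'|\ge n_+/2$ and we use $\alpha<3/2$, from the remaining region, where $|x-x'|\le3n(x)$. The Schur test gives \eqref{wt}.

{\it Step 3: an approximate inverse.} In this step $\|g\|$ stands for either $\|g\|_2$ or $\|n^\alpha g\|_2$. The weight $n$ varies by a bounded factor on each ball $B(x_j,2R)$, and these balls have bounded overlap. Given $g\in L^2(\T)$, let $\varphi_j=(D+v_j)^{-1}(1_{K_j}g)$ on $\R^3$. By Lemma 3.1,
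\begin{equation}\label{phij}
R^{-1}\|\varphi_j\|_{L^2(B(x_j,2R))}+\|\varphi_j\|_6+\|\nabla\varphi_j\|_2\le C\|g\|_{L^2(K_j)} .
\end{equation}
The function $\psi_1=\sum_j\theta_j\varphi_j$ satisfies $(D+U-z)\psi_1=g+g_1+g_2$, where
\[
g_1=\sum_j(D\theta_j)\varphi_j,\qquad g_2=\sum_j(U-v_j-z)\theta_j\varphi_j .
\]
From \eqref{sub} and \eqref{phij} we get
\[
\|g_1\|+R\|\nabla g_1\|\le C\|g\|,\qquad\|g_2\|\le CR^{-1}\|g\| .
\]
The error $g_1$ is not small, but it varies slowly, and we remove it with the corrector. Let $f=(D-z)^{-1}g_1\in H^2(\T)$. By \eqref{corr}, $(D+U-z)(\Phi f)=g_1+g_3$, with
\[
g_3=-i\sum_l\sigma_l(\Phi-1)\partial_lf+(i\eta-z)(\Phi-1)f .
\]
Put $k=(\nabla f,\eta f)=\mathcal Kg_1$. By the H\"older and Sobolev inequalities on $K_j$,
\[
\|g_3\|_{L^2(K_j)}\le C\delta R^{1/2}\|k\|_{L^3(K_j)}\le C\delta\big(\|k\|_{L^2(K_j)}+R\|\nabla k\|_{L^2(K_j)}\big).
\]
Since $\mathcal K$ commutes with derivatives, Step 2 gives $\|g_3\|\le C\delta\|g\|$.

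Thus the linear map $\mathcal Pg=\psi_1-\Phi f\in H^1(\T)$ satisfies $(D+U-z)\mathcal P=1+\mathcal E$, where $\|\mathcal E\|\le C(\delta+R^{-1})$ in both norms. We choose $\delta$ and $R_1$ to make this at most $1/2$. Then $(D+U-z)^{-1}=\mathcal P(1+\mathcal E)^{-1}$.

{\it Step 4: conclusion.} On $\T$ we have $\|f\|_6\le C(\|\nabla f\|_2+\eta\|f\|_2)$. With Step 1 and \eqref{phij}, this gives $\|\mathcal Pg\|_6\le C\|g\|_2$, which proves \eqref{sob}. In the same way, \eqref{wt}, \eqref{phij} and $R\le n$ give $\|n^{\alpha-1}\mathcal Pg\|_2\le C\|n^\alpha g\|_2$. Both signs of $z$ were allowed, so for every $y$,
\begin{equation}\label{half}
\|\jb{\cdot-y}^{\alpha-1}G\chi_y\|+\|\jb{\cdot-y}^{\alpha-1}G^*\chi_y\|\le C_R .
\end{equation}
This proves \eqref{decay} when $r=|x-y|\le10$. For $r>10$, take a cutoff $\vartheta$ equal to one on $B(y,r/4)$, supported in $B(y,r/2)$, with $|\nabla\vartheta|\le C/r$. Then $\chi_xG\chi_y=-\chi_xG(D\vartheta)G\chi_y$. The support of $\nabla\vartheta$ is at distance at least $r/4$ from $x$ and from $y$. Using \eqref{half} twice, we get the bound $C_Rr^{1-2\alpha}=C_Rr^{-\gamma}$. $\Box$

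\medskip
We now construct a random subcritical potential. Let $\varepsilon>0$ be small, and write
\[
W=\sqrt{1-\varepsilon^2}\,W_1+\varepsilon W_2
\]
with independent white noises $W_1,W_2$. The first will determine the rare regions, and the second will be used for averaging. Let $\Lambda=[-L/2,L/2)^3$. The superscript ``per'' means that the noise is restricted to $\Lambda$ and extended periodically. Let $j_\varepsilon\ge0$ be an even smooth mollifier supported in $B(0,\varepsilon)$. On $\T$ we define
\begin{gather}
w=\lambda\sqrt{1-\varepsilon^2}\;j_\varepsilon*W_1^\per,\qquad Y=\lambda V^\per-u*w,\notag\\
\tilde w(x)=\frac{\sqrt{2S}\;w(x)}{\max\{\sqrt{2S},\,\|w\|_{L^2(B(x,6R))}\}},\qquad U=u*\tilde w+Y .\label{defU}
\end{gather}
The reference operator is $D+U$.

The truncation $w\mapsto\tilde w$ has two properties:
\begin{equation}\label{trunc}
\tfrac12\|\tilde w\|_{L^2(B(x,3R))}^2\le S,\qquad\|\tilde w-\tilde w'\|_2\le C\|w-w'\|_2 .
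\end{equation}
To prove them, let $m(x)$ be the denominator in \eqref{defU}. On a ball $B$ of radius $3R$ we have $m\ge\|w\|_{L^2(B)}$, so $\int_B|w|^2m^{-2}\le1$. This is the first property. Next,
\[
|\tilde w-\tilde w'|(x)\le|w-w'|(x)+|w(x)|\,m(x)^{-1}\|w-w'\|_{L^2(B(x,6R))}.
\]
The second property follows by squaring, using Fubini's theorem, and covering a ball of radius $6R$ by a bounded number of balls of radius $3R$.

We need some standard Gaussian estimates \cite{Bo}. A function $g$ of the noise is called $\ell$-Lipschitz if a shift of the noise by $h\in L^2$ changes it by at most $\ell\|h\|_2$. For real $\ell$-Lipschitz functions $g,g_1,\dots,g_n$ and $r>0$,
\begin{equation}\label{gauss}
\begin{gathered}
\operatorname{Var}g\le\ell^2,\qquad\P\{g>\E g+r\}\le e^{-r^2/(2\ell^2)},\\
\E\max_jg_j\le\max_j\E g_j+\ell\sqrt{2\log n}.
\end{gathered}
\end{equation}
Suppose that a kernel $k$ obeys the H\"older bound of (H2) with a fixed constant, and that $b=\|\jb{x}^2k\|_2\le1$. Then $\sup_{Q_y}|k*W|$ is $Cb$-Lipschitz, and its mean is at most $Cb^{1/2}$ by Dudley's entropy bound. Hence
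\begin{equation}\label{dudley}
\E\sup_\Lambda|k*W|\le Cb^{1/2}\sqrt{\log L}.
\end{equation}
The same statements hold for $W^\per$, uniformly in $L$.

\head{Proposition 3.3.} {\it One can fix $R\ge R_1$ and $\varepsilon>0$ so that the following holds for all small $\lambda$ and all odd $L$ with $R^2\le L\le e^{S/\lambda^2}$. Let
\[
X=\max\{\delta^{-1}F(U),\ 2R^2\|Y\|_\infty\}.
\]
Then \eqref{sob} and \eqref{decay} hold when $X\le1$, the function $\min\{X,1\}$ is $1$-Lipschitz in $(W_1,W_2)$, and $\P\{X>1/2\}\le e^{-3S/\lambda^2}$.}

\medskip\noindent{\bf Proof.} We choose first $R$ large, then $\varepsilon$ small, and then $\lambda$ small. The constants $C$ depend on none of these. For $0\le s\le1$, let $G,\Phi$ be associated with $sU$, and put
\[
X_s=\max\{\delta^{-1}F(sU),\,2R^2\|Y\|_\infty\},\qquad\bar X_s=\min\{X_s,1\}.
\]
If $X_s\le1$, then $sU$ is subcritical, with $w_x=s\tilde w1_{B(x,3R)}$. Indeed, by \eqref{trunc} and (H2), the rest of $\tilde w$ contributes at most $CR^{-3}$ to $u*\tilde w$ on $B(x,2R)$. So Proposition 3.2 applies whenever $X_s\le1$.

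{\it Step 1: Lipschitz bounds.} We have
\[
Y=\lambda\sqrt{1-\varepsilon^2}\,(u-u*j_\varepsilon)*W_1^\per+\lambda\varepsilon\,u*W_2^\per .
\]
For both kernels, the number $b$ in \eqref{dudley} tends to zero with $\varepsilon$. Also $\lambda^2\log L\le S$. We can therefore choose $\varepsilon$ so that $2R^2\|Y\|_\infty$ is $\lambda R^{-1/2}$-Lipschitz and has mean at most $1/16$.

Consider two values of the noise that differ by $h$, and mark the second by a prime. By \eqref{conv} and \eqref{trunc}, $\|U'-U\|_q\le C\lambda\|h\|_2$ for $2\le q\le\infty$. Suppose that $X_s\le1$ and $X_s'\le1$. The identity $\Phi'-\Phi=-sG(U'-U)\Phi'$ and \eqref{sob} bound $\|\Phi'-\Phi\|_6$ by $C\lambda\|h\|_2$. Equation \eqref{corr} gives the same bound for $\|D(\Phi'-\Phi)\|_6$. With \eqref{point}, we find
\begin{equation}\label{lipPhi}
\|\Phi'-\Phi\|_6+\|\Phi'-\Phi\|_\infty\le C\lambda\|h\|_2 .
\end{equation}
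Thus $X_s$ is $\ell$-Lipschitz on the set $\{X_s\le1\}$, where $\ell=C_1\lambda R^{-1/2}$ and $C_1$ depends only on $u,S$. Since $X_s$ is continuous along segments in directions $h\in L^2$, the function $\bar X_s$ is $\ell$-Lipschitz everywhere.

Put
\[
\zeta=\min\{1,2(1-\bar X_s)\},\qquad\Psi=\zeta\,(\Phi-1).
\]
The cutoff $\zeta$ is $2\ell$-Lipschitz. It equals one for $X_s\le1/2$ and zero for $X_s\ge1$. By \eqref{sob} and \eqref{lipPhi}, $\Psi(x)$ is bounded by $C$ and is $C\lambda$-Lipschitz. Likewise, the functions $g_j=R^{-1/2}\|\Psi\|_{L^6(K_j)}$ are $C\ell$-Lipschitz. The field $\Psi$ is stationary on $\T$, because $\zeta$ is invariant under translations of the noise.

{\it Step 2: the mean of the corrector.} Let $\av$ denote the expectation combined with the average over $\T$, and put $Z=\av\Phi$. The reflection $x\mapsto-x$ transforms $D+sU$ into $-(D-sU(-\cdot))$. Since $u$ and $j_\varepsilon$ are even, $-U(-\cdot)$ has the same law as $U$. Hence
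\[
\av(G1)=-\av(G^*1)=-(\av(G1))^*,
\]
so the matrix $Z$ is Hermitian. The Ward identity $G-G^*=2i\eta G^*G$ then gives $\av(\Phi^*\Phi)=Z$. Consequently,
\begin{equation}\label{ward}
\av\big((\Phi-1)^*(\Phi-1)\big)=1-Z,\qquad\av\big((\Phi-Z)^*(\Phi-Z)\big)=Z(1-Z).
\end{equation}

{\it Step 3: a bound that improves itself.} Suppose that $\E\bar X_s\le1/4$. By \eqref{gauss},
\begin{equation}\label{tail}
\P\{X_s>1/2\}\le e^{-R/(32C_1^2\lambda^2)}\le C\lambda^2 .
\end{equation}
Since $\|\eta G\|\le1$, the spatial average of $|\Phi|^2$ is always at most $2$. Hence $\av|\Phi-1-\Psi|^2\le C\lambda^2$. The variance bound in \eqref{gauss}, applied to the entries of $\Psi(x)$, now gives
\[
\av|\Phi-1-\E\Psi(0)|^2\le C\lambda^2 .
\]
It follows that $\av|\Phi-Z|^2\le C\lambda^2$ and $|Z-1-\E\Psi(0)|\le C\lambda$. By stationarity and the definition of $F$, we have $|\E\Psi(0)|\le\delta\le1/4$. Thus $Z\ge1/2$ for small $\lambda$, and \eqref{ward} yields
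\[
\E|\Psi(x)|^2\le\Tr(1-Z)\le2\Tr Z(1-Z)\le C\lambda^2 .
\]
As $\Psi$ is bounded, $\E g_j\le C\lambda^{1/3}$. There are at most $L^3$ cubes $K_j$, and $\zeta F(sU)\le C\max_jg_j$. The last inequality in \eqref{gauss} gives
\[
\E\bar X_s\le\P\{X_s>1/2\}+C\,\E\max_jg_j+\tfrac1{16}\le C\lambda^{1/3}+CR^{-1/2}+\tfrac1{16}.
\]
For large $R$ and small $\lambda$, this is at most $1/8$.

We have shown that $\E\bar X_s\le1/4$ implies $\E\bar X_s\le1/8$. At $s=0$ we have $\Phi=1$, so $\E\bar X_0\le1/16$. The function $\E\bar X_s$ is continuous in $s$, by dominated convergence. Hence $\E\bar X_1\le1/8$, and \eqref{tail} holds for $s=1$. It remains to require $R\ge96C_1^2S$ and $\ell\le1$. $\Box$

\section{Proof of Theorem 1.2.}

Lemma 3.1 shows that $0<S_*<\infty$.

\head{The lower bound.} Let $w\in L^2$ be real, and let $0\ne\psi\in H^1$ solve $(D+u*w)\psi=0$. For large $r$, we apply Lemma 2.2 with $f=\theta(\cdot/r)\psi$, and with $h$ the $L^2$-normalization of $h_0+r^{-3/2}1_{B(0,3r)}$. With $c>0$ independent of $r$, we have $a\ge c\,u*h_0$ everywhere and $a\ge cr^{-3/2}$ on $B(0,2r)$. Moreover, $\|(D+u*w)f\|_2\le C/r$. Hence $\kappa_0\le Cr^{-1/4}$.

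We choose $w$ with $\frac12\|w\|_2^2$ close to $S_*$, then $r$ large, and finally $\lambda$ small. For intervals in the window of Theorem 1.2 we have $E_I\to0$ as $\lambda\to0$. So \eqref{low} gives the lower bound in \eqref{thm2}.

\head{The upper bound.} Fix $0<S'<S<S_*$, and take $R,\varepsilon$ from Proposition 3.3. From now on, constants may depend on all of these, but not on $\lambda$ or $I$. Put
\[
p=e^{-S'/\lambda^2},
\]
and let $L$ be the least odd integer with $L\ge p^{-3/4}$. We will prove that, for small $\lambda$ and every compact interval $I\subset[-\eta,\eta]$,
\begin{equation}\label{goal}
\nu_\lambda(I)\le C\lambda^{-6}p\,|I| .
\end{equation}
Since $\eta=1/L\ge e^{-3S_*/(4\lambda^2)}$ for small $\lambda$, and $S'<S_*$ is arbitrary, this will finish the proof. By \eqref{loc}, it is enough to bound $\E\|BP\|_\HS^2$ for each $B\in\{B_0,B_1,B_2\}$.

{\it Step 1: comparison with the reference operator.} Let $w,\tilde w,U$ be given by \eqref{defU}, and let $\Theta=\theta(8\,\cdot/L)$. Then
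\[
\Theta(\lambda V-U)=M_*+e,\qquad M_*=\Theta\;u*\big(1_\Lambda(w-\tilde w)\big),
\]
where
\[
e=\Theta\;u*\big(\lambda(W-W^\per)+1_{\Lambda^c}(w-\tilde w)\big).
\]
The source in the last convolution is supported at distance at least $L/4$ from $\supp\Theta$. We may therefore replace $u$ there by $(1-\Theta)u$, whose weighted $L^2$-norms decay faster than any power of $L$. By \eqref{trunc} and \eqref{dudley}, for small $\lambda$ we have $\E\|e\|_\infty\le L^{-2}$, and $e$ is $L^{-2}$-Lipschitz with values in $L^\infty$.

We now redefine the cutoff by
\[
\hat X=\max\Big\{X,\ L\|e\|_\infty,\ \lambda^2\sup_{B(0,4)}|V|\Big\},\qquad\zeta=\min\{1,2(1-\hat X)_+\}.
\]
By Proposition 3.3 and \eqref{gauss}, $\zeta$ is $C$-Lipschitz and $\P\{\zeta<1\}\le p^2$ for small $\lambda$.

We identify $\Lambda$ with $\T$. Since $B=B\Theta=BG(D+U-i\eta)\Theta$ on the domain of $H_\lambda$, we have
\begin{equation}\label{decomp}
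\begin{split}
BP={}&(1-\zeta)BP+\zeta BG\,\Theta H_\lambda P\\
&+\zeta BG\big((D\Theta)-i\eta\Theta-e\big)P-\zeta BG\,M_*P\\
={}&(i)+(ii)+(iii)+(iv).
\end{split}
\end{equation}
This takes the place of the expansion in \cite[section 2]{HKS}. The squared Hilbert--Schmidt norm of $(iv)$ contains the perturbation $M_*$ on both sides of $P$.

To estimate $(i)$, we shift $W_2$ in the direction $h_0$, and apply Lemma 2.3 with $\mu=\lambda\varepsilon$ and $A=(1-\zeta)Ba^{-1/2}$. Both $A$ and $A'$ vanish almost everywhere on $\{\zeta=1\}$. By \eqref{Bk} and the Cauchy--Schwarz inequality,
\begin{equation}\label{term1}
\E\|(i)\|_\HS^2\le C\lambda^{-1}|I|\,\P\{\zeta<1\}^{1/2}\le C\lambda^{-1}p\,|I| .
\end{equation}

{\it Step 2: averaging where the perturbation lives.} Let $\partial$ now denote the derivative in any unit direction of $W_2$. Let $d\ge0$ be supported in $\Lambda$, constant on each unit cube, and a function of $W_1$ alone. Let $M$ be a matrix-valued function, supported in $\supp\Theta$ and affine in $W_2$. Assume that $|M|+|\partial M|\le u*d$ whenever $\zeta>0$. We claim that
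\begin{equation}\label{claim}
\E\|\zeta BGMP\|_\HS^2\le C\lambda^{-5}|I|\,\E\{J_1J_2\},
\end{equation}
where
\[
J_1=\|\jb{x}^{-3/2}d\|_2,\qquad J_2=\int\jb{x}^{-7/3}d(x)\,dx .
\]

We condition on $W_1$, and may assume that $d\ne0$. We shift $W_2$ in the direction $h=\jb{x}^{-3/2}d/J_1$. The shift by $th$ adds $\lambda\varepsilon ta$ to $H_\lambda$, where $a=u*h$. Since $u\ge0$, the Cauchy--Schwarz inequality gives
\[
(u*d)^2\le J_1\,a\;u*(\jb{x}^{3/2}d).
\]
Thus, when $\zeta>0$, we can write $M=ma^{1/2}$ with $(|m|+|\partial m|)^2\le J_1\,u*(\jb{x}^{3/2}d)$.

We apply Lemma 2.3 to $A=\zeta BGm$. When $\zeta>0$, \eqref{Bk} gives $\|B\|_\HS+\|\partial B\|_\HS\le C\lambda^{-2}$. Also $\partial G=-\lambda\varepsilon\,G(u*h^\per)G$. By \eqref{conv}, \eqref{decay} and $2\gamma>3$,
\[
\|\chi_x(\partial G)\chi_y\|\le C\Big(\sum_z\jb{x-z}^{-2\gamma}\jb{z-y}^{-2\gamma}\Big)^{1/2}\le C\jb{x-y}^{-\gamma}.
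\]
So $\partial G$ obeys the same bound as $G$. For any bounded operator $T$ we have $\|Tm\|^2\le\sum_y\|T\chi_y\|^2\sup_{Q_y}|m|^2$. It follows that, for almost every $t$,
\[
\|A\|_\HS^2+\|A'\|_\HS^2\le C\lambda^{-4}J_1\sum_y\jb{y}^{-2\gamma}\sup_{Q_y}u*(\jb{x}^{3/2}d)\le C\lambda^{-4}J_1J_2 .
\]
In the last step we used that $d$ is constant on unit cubes, that $\|u\|_{L^1(Q_y)}$ decays rapidly, and that $2\gamma-3/2=7/3$. The right side does not depend on $W_2$, so Lemma 2.3 gives \eqref{claim}.

{\it Step 3: the terms of size $1/L$.} Since $\|H_\lambda P\|\le\eta$, we have $\|(ii)\|_\HS\le\|\zeta BG(\eta\Theta)P\|_\HS$. On $\supp\Theta$ we have $u*1_\Lambda\ge c$. So \eqref{claim} applies to both $(ii)$ and $(iii)$, with $d=CL^{-1}1_\Lambda$. For this choice,
\begin{equation}\label{term23}
J_1J_2\le CL^{-1}\sqrt{\log L}\cdot L^{-1/3}\le C\lambda^{-1}p .
\end{equation}

{\it Step 4: the rare regions.} The function $M_*$ depends only on $W_1$. We apply \eqref{claim} to $(iv)$, with $d$ equal to $d_y=\sup_{Q_y}|w-\tilde w|$ on each $Q_y\subset\Lambda$.

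By \eqref{defU}, $d_y\le\sup_{Q_y}|w|$, and $d_y=0$ unless $\|w\|_{L^2(B(y,7R))}>\sqrt{2S}$. This norm is $\lambda$-Lipschitz, because $\|j_\varepsilon\|_1=1$, and its mean is at most $C\lambda$. By \eqref{gauss},
\[
\P\{d_y\ne0\}\le\exp\big(-(\sqrt{2S}-C\lambda)^2/(2\lambda^2)\big).
\]
All moments of $\sup_{Q_y}|w|$ are bounded, and $S'<S$. H\"older's inequality therefore gives $\E d_y\le p$ and $\E d_y^2\le p$ for small $\lambda$. The variables $d_y$ and $d_{y'}$ are independent when $y$ and $y'$ are more than $16R$ apart on $\T$. Hence
\[
\E J_1^2\le Cp\log L,\qquad\E J_2\le CpL^{2/3}\le Cp^{1/2},\qquad
\operatorname{Var}J_2\le Cp\sum_y\jb{y}^{-14/3}\le Cp .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{term4}
\E\{J_1J_2\}\le Cp\sqrt{\log L}\le C\lambda^{-1}p .
\end{equation}

Inserting \eqref{term1}--\eqref{term4} into \eqref{decomp}, we obtain \eqref{goal}. $\Box$

\section{Further Comments and Conjectures.}

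Lemma 2.1(ii) needs no information about the potential away from the support of $f$. It therefore also addresses the question of Hislop and M\"uller \cite{HM} on lower bounds for continuum Schr\"odinger operators. Under a covering condition, the localization hypothesis of \cite{DGHKM} is not needed.

\head{Proposition 5.1.} {\it Let $H_\omega=-\Delta+V_0+\sum_{j\in\Z^d}\omega_jb(\cdot-j)$ on $L^2(\R^d)$, with $V_0$ real, bounded and $\Z^d$-periodic. Let $b\ge0$ be bounded with compact support, and suppose that $b_\per=\sum_jb(\cdot-j)$ is bounded below by a positive constant. Let the $\omega_j$ be bounded and iid, with a density bounded below by a positive constant on $[0,1]$. If $E_0\in\sigma(-\Delta+V_0+t_0b_\per)$ for some $0<t_0<1$, then the DOS measure satisfies $\nu(I)\ge c|I|$, with $c>0$, for all intervals $I$ in a neighborhood of $E_0$.}

\medskip\noindent{\bf Proof.} Put $\kappa=\frac12\min\{t_0,1-t_0\}$ and let $0<\delta\le\kappa$. Choose a unit vector $f\in C_0^\infty$ with $\|(-\Delta+V_0+t_0b_\per-E_0)f\|\le\delta$. Let $J$ be the finite set of $j$ for which $\supp b(\cdot-j)$ meets $\supp f$. The function $a=\sum_{j\in J}b(\cdot-j)$ equals $b_\per$ on $\supp f$.

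For $j\in J$, write $\omega_j=t_0+s+y_j$, with $y_{j_0}=0$ at one site $j_0$. If $|y_j|\le\delta$ and $|z-E_0|\le2\delta$, then at $s=0$ we have $\|a^{-1/2}(H_\omega-z)f\|\le C\delta$ and $\|a^{1/2}f\|\ge c$. These constants do not depend on $\delta$ or on the couplings outside $J$. For small $\delta$, Lemma 2.1(ii) thus applies to every compact interval $I\subset[E_0-\delta,E_0+\delta]$. The joint density of $(s,y)$ is bounded below on $\{|s|\le\kappa,\ |y_j|\le\delta\}$. Hence $\nu(I)\ge c\,\E\|1_I(H_\omega)af\|^2\ge c'|I|$. $\Box$

\medskip
Several questions about the Weyl operator remain open. Theorem 1.2 gives the exponential order of $\rho_\lambda$ but not its prefactor, which we expect to be a power of $\lambda$. We have not shown that $\rho_\lambda$ is continuous, and we expect that $\rho^-(\lambda)=\rho^+(\lambda)$. Comparison with the free DOS suggests that the factor $3/4$ in the energy window can be replaced by $1/2$. More precisely, we conjecture that $\rho_\lambda(E)$ is comparable to $E^2+\rho^-(\lambda)$ for $|E|\le1$, uniformly for small $\lambda$. Finally, the states at the node are predicted in \cite{NHS} to be diffusive. Our estimates say nothing about their spectral type.

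\begin{thebibliography}{99}

\bibitem{AFP} G.\ Antinucci, L.\ Fresta, M.\ Porta: A supersymmetric hierarchical model for weakly disordered 3d semimetals, {\it Ann.\ Henri Poincar\'e} {\bf 21}, 3499--3574 (2020).

\bibitem{AL} M.\ Avellaneda, F.-H.\ Lin: Compactness methods in the theory of homogenization, {\it Comm.\ Pure Appl.\ Math.} {\bf 40}, 803--847 (1987).

\bibitem{BDH} A.\ Black, R.\ Drogin, F.\ Hern\'andez: Self-consistent equations and quantum diffusion for the Anderson model, preprint (2025).

\bibitem{Bo} V.\ I.\ Bogachev: {\it Gaussian measures}, Providence: American Mathematical Society, 1998.

\bibitem{BDA} M.\ Buchhold, S.\ Diehl, A.\ Altland: Vanishing density of states in weakly disordered Weyl semimetals, {\it Phys.\ Rev.\ Lett.} {\bf 121}, 215301 (2018).

\bibitem{CH} J.\ M.\ Combes, P.\ D.\ Hislop: Localization for some continuous, random Hamiltonians in $d$-dimensions, {\it J.\ Funct.\ Anal.} {\bf 124}, 149--180 (1994).

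\bibitem{CHK} J.\ M.\ Combes, P.\ D.\ Hislop, F.\ Klopp: H\"older continuity of the integrated density of states for some random operators at all energies, {\it Int.\ Math.\ Res.\ Not.} {\bf 2003}, 179--209.

\bibitem{DGHKM} A.\ Dietlein, M.\ Gebert, P.\ D.\ Hislop, A.\ Klein, P.\ M\"uller: A bound on the averaged spectral shift function and a lower bound on the density of states for random Schr\"odinger operators on $\R^d$, {\it Int.\ Math.\ Res.\ Not.} {\bf 2018}, 6673--6697.

\bibitem{Fr} E.\ Fradkin: Critical behavior of disordered degenerate semiconductors II, {\it Phys.\ Rev.\ B} {\bf 33}, 3263--3268 (1986).

\bibitem{GO} A.\ Gloria, F.\ Otto: An optimal variance estimate in stochastic homogenization of discrete elliptic equations, {\it Ann.\ Probab.} {\bf 39}, 779--856 (2011).

\bibitem{HKS} P.\ D.\ Hislop, F.\ Klopp, J.\ H.\ Schenker: Continuity with respect to disorder of the integrated density of states, {\it Illinois J.\ Math.} {\bf 49}, 893--904 (2005).

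\bibitem{HM} P.\ D.\ Hislop, P.\ M\"uller: A lower bound for the density of states of the lattice Anderson model, {\it Proc.\ Amer.\ Math.\ Soc.} {\bf 136}, 2887--2893 (2008).

\bibitem{NHS} R.\ Nandkishore, D.\ A.\ Huse, S.\ L.\ Sondhi: Rare region effects dominate weakly disordered three-dimensional Dirac points, {\it Phys.\ Rev.\ B} {\bf 89}, 245110 (2014).

\bibitem{PHD} J.\ H.\ Pixley, D.\ A.\ Huse, S.\ Das Sarma: Rare-region-induced avoided quantum criticality in disordered three-dimensional Dirac and Weyl semimetals, {\it Phys.\ Rev.\ X} {\bf 6}, 021042 (2016).

\bibitem{PW} J.\ H.\ Pixley, J.\ H.\ Wilson: Rare regions and avoided quantum criticality in disordered Weyl semimetals and superconductors, {\it Ann.\ Physics} {\bf 435}, 168455 (2021).

\bibitem{Si} B.\ Simon: {\it Trace ideals and their applications}, second edition, Providence: American Mathematical Society, 2005.

\bibitem{St} E.\ M.\ Stein: Note on singular integrals, {\it Proc.\ Amer.\ Math.\ Soc.} {\bf 8}, 250--254 (1957).

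\bibitem{Th} B.\ Thaller: {\it The Dirac equation}, Berlin: Springer, 1992.

\bibitem{We} F.\ Wegner: Bounds on the density of states in disordered systems, {\it Z.\ Phys.\ B} {\bf 44}, 9--15 (1981).

\bibitem{WHDP} J.\ H.\ Wilson, D.\ A.\ Huse, S.\ Das Sarma, J.\ H.\ Pixley: Avoided quantum criticality in exact numerical simulations of a single disordered Weyl cone, {\it Phys.\ Rev.\ B} {\bf 102}, 100201(R) (2020).

\end{thebibliography}
\end{document}
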